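\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\re}{Re}

\title[Interpolating sequences in the polydisc]{The Agler--McCarthy theorem on interpolating sequences fails in four variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Agler and McCarthy proved that a sequence in the bidisc is interpolating for $H^\infty$ exactly when the normalized Gram matrices of all admissible kernels are uniformly bounded above and below. Their condition is sufficient in every polydisc. We show that it is not necessary in four or more variables. We construct an interpolating sequence for $H^\infty$ and a holomorphic admissible kernel whose Gram matrix on that sequence is unbounded. In particular, the sequence is not a finite union of interpolating sequences for the Schur--Agler algebra. The case of three variables is left open.
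\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and its background}
A set $\Lambda$ in the polydisc $\D^d$ is \textit{interpolating} for an algebra of bounded holomorphic functions if every bounded function on $\Lambda$ is the restriction of an element of the algebra. The basic problem about such sets is an old one.

\begin{ques}\label{q:general}
Which sequences are interpolating for $H^\infty(\D^d)$?
\end{ques}

In one and two variables the answer can be given in terms of Gram matrices of reproducing kernels. (The terminology is explained in \S\ref{subsec:setting}.) We recall both cases.

\textbf{The disc:} By the theorem of Carleson \cite{Carleson}, in the form given to it by Shapiro and Shields \cite{SS}, a sequence is interpolating for $H^\infty(\D)$ if and only if the normalized Gram matrix of the Szeg\H{o} kernel is bounded above and below.

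\textbf{The bidisc:} Agler and McCarthy \cite{AM}, see also \cite{AMbook}, replaced the Szeg\H{o} kernel by the family of all admissible kernels. They proved that $\Lambda$ is interpolating for $H^\infty(\D^2)$ if and only if there is a constant $C$ such that
\begin{equation}\label{eq:AM}
C^{-1}I\le G^k_\Lambda\le CI\qquad\text{for every admissible kernel }k.
\end{equation}

For general $d$, condition \eqref{eq:AM} describes the interpolating sequences of the Schur--Agler algebra, which was introduced in \cite{Agler} and is contained in $H^\infty(\D^d)$. So \eqref{eq:AM} is always sufficient. The proof of its necessity for $d=2$ rests on And\^o's theorem \cite{Ando}, which makes the two algebras equal. This leaves the following question, which to our knowledge has not been answered for any $d\geq3$.

\begin{ques}\label{q:AM}
Does every interpolating sequence for $H^\infty(\D^d)$ satisfy \eqref{eq:AM}?
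\end{ques}

We shall show that the answer is negative for every $d\ge4$.

Two earlier lines of work are close to this question. Berndtsson, Chang and Lin \cite{BCL} showed that the direct analogue of Carleson's product condition is sufficient but not necessary in the polydisc. This happens already for $d=2$, where \eqref{eq:AM} is necessary. Varopoulos \cite{Varopoulos} and Crabb and Davie \cite{CD} showed that And\^o's theorem fails for $d\geq3$, so that the two algebras have different norms. Question \ref{q:AM} is insensitive to constant factors, and so their examples do not decide it. Even inequivalence of the two norms would not evidently be enough, since we must detect it by function values on sets with bounded interpolation constants.

\subsection{The setting}\label{subsec:setting}
The coordinates of $\lambda\in\D^d$ are denoted by $\lambda_1,\dots,\lambda_d$.

\begin{definition}
A \textit{kernel} on a set $X\subset\D^d$ is a function $k:X\times X\to\C$ whose restriction to each finite subset of $X$ is a positive definite matrix. It is \textit{admissible} if the function
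\[
(1-\lambda_r\overline{\mu_r})\,k(\lambda,\mu)
\]
is positive semidefinite for each $r=1,\dots,d$. For $\Lambda\subset X$, its \textit{normalized Gram matrix} is
\[
G^k_\Lambda=\left[\frac{k(\lambda,\mu)}{\sqrt{k(\lambda,\lambda)k(\mu,\mu)}}\right]_{\lambda,\mu\in\Lambda}.
\]
\end{definition}

Admissibility says that multiplication by each coordinate is a contraction on the Hilbert space with reproducing kernel $k$. The norm of $G^k_\Lambda$ on $\ell^2(\Lambda)$ is
\begin{equation}\label{eq:gramnorm}
\norm{G^k_\Lambda}=\sup_x\frac{\sum_{\lambda,\mu}k(\lambda,\mu)\overline{x_\lambda}x_\mu}{\sum_\lambda k(\lambda,\lambda)|x_\lambda|^2},
\end{equation}
where $x$ runs over the nonzero finitely supported vectors.

\begin{definition}
The \textit{Schur--Agler algebra} consists of the holomorphic functions $f$ on $\D^d$ for which $\norm{f}_{\SA}=\sup\norm{f(T_1,\dots,T_d)}$ is finite. The supremum is taken over all commuting Hilbert space operators with $\norm{T_r}<1$.

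The \textit{interpolation constant} $M(\Lambda)$ is the least $M\le\infty$ such that every function on $\Lambda$ bounded by $1$ has a holomorphic extension with $\norm f_\infty\le M$. The constant $M_{\SA}(\Lambda)$ is defined in the same way with $\norm f_{\SA}$. Both minima are attained, by normal families.
\end{definition}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $d\ge4$. There exist an interpolating sequence $\Lambda$ for $H^\infty(\D^d)$ and an admissible kernel $k$ on $\D^d$, holomorphic in its first variable, such that $G^k_\Lambda$ is unbounded.
\end{theorem}

Almost all of the work goes into the following finite version.

\begin{theorem}\label{thm:finite}
There is an absolute constant $M_0$ with the following property. For every integer $K\ge60$ there exist a finite set $\Lambda\subset\D^4$ and an admissible kernel $k$ on $\Lambda$ such that
\[
M(\Lambda)\le M_0\qquad\text{and}\qquad\norm{G^k_\Lambda}\ge K/60 .
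\]
\end{theorem}

These theorems have two consequences.

\begin{cor}\label{cor:union}
For $d\ge4$ there is an interpolating sequence for $H^\infty(\D^d)$ which is not a finite union of interpolating sequences for the Schur--Agler algebra.
\end{cor}

\begin{cor}\label{cor:vN}
For $d\geq4$ there is no constant $C$ such that $\norm{p(T_1,\dots,T_d)}\le C\norm p_\infty$ for all polynomials $p$ and all commuting contractions $T_1,\dots,T_d$.
\end{cor}

Corollary \ref{cor:vN} concerns von Neumann's inequality up to a constant, a problem discussed by Hartz \cite{Hartz}. We record it as a by-product and claim no priority for it.

\begin{remark}
Several classical devices enter the proof. Damping a sum by the exponential of an analytic majorant is an idea of Jones \cite{Jones}. Analytic cut-off functions are used systematically by Bourgain \cite{Bourgain}. The analytic completion of a Riesz product in Lemma \ref{lem:signal} is a Hardy martingale in the sense of Garling \cite{Garling}, and the passage from independent variables to lacunary powers is standard. The new ingredients are an arrangement of scales in four coordinates and a kernel adapted to it.
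\end{remark}

\subsection{Organization of the paper}
In \S\ref{sec:pre} we define the sets of Theorem \ref{thm:finite}. They are unions of pieces, each with its own scale in each coordinate. In \S\ref{sec:simple} we show that the Szeg\H{o} kernel stays admissible when its entries between different pieces are multiplied by a large constant. The bound for $M(\Lambda)$ is harder. We construct the cut-off functions it needs in \S\ref{sec:cutoff} and prove it in \S\ref{sec:difficult}. The main results are deduced in \S\ref{sec:proofs}, and \S\ref{sec:final} discusses three variables. The appendix contains the proofs of two standard lemmas.

\section{Preliminaries: four orders and a family of finite sets}\label{sec:pre}

\subsection{Two standard lemmas}

\begin{lemma}\label{lem:glue}
Let $\Lambda$ be a finite or countable disjoint union of sets $\Lambda_j$ with $M(\Lambda_j)\le M$. Suppose that there are $h_j\in H^\infty(\D^d)$ and constants $C,c>0$ such that $\sum_j|h_j|\le C$ on $\D^d$ and
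\[
|h_j|\ge c,\qquad \sum_{i\ne j}|h_i|\le\frac{c}{2M}\qquad\text{on }\Lambda_j .
\]
Then $M(\Lambda)\le 2CM/c$.
\end{lemma}

\begin{lemma}\label{lem:gram}
If $k$ is an admissible kernel on $\Lambda$, then $\norm{G^k_\Lambda}\le M_{\SA}(\Lambda)^2$.
\end{lemma}

\subsection{The index set}
Fix an integer $K\ge60$. Let $m$ be a positive integer, which will be chosen in \S\ref{sec:cutoff} in terms of $K$. Put
\[
\theta=K^{-4},\qquad L=32K^8,\qquad A=\{1,\dots,L\}^4,\qquad J=A\times\{1,\dots,m\},
\]
and
\begin{equation}\label{eq:QP}
Q=\theta|J|,\qquad P=KQ .
\end{equation}
Then $Q$ is an integer and $Q\ge8$. We call the elements of $A$ \textit{blocks} and write $J_a=\{a\}\times\{1,\dots,m\}$. The indices $r,s,t\in\{1,2,3,4\}$ are called \textit{directions}.

Consider the sign vectors
\[
\sigma^1=\sigma^4=\sigma^5=(+,+,-,-),\qquad\sigma^2=(+,-,+,-),\qquad\sigma^3=(+,-,-,+).
\]
If $i,j\in J$ first differ in their $p$-th entry, we declare that
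\[
i<_rj\quad\Longleftrightarrow\quad\sigma^p_r\,(j_p-i_p)>0 .
\]
This defines four lexicographic orders on $J$. The same rule defines four orders on $A$, and if $a<_rb$ then all of $J_a$ precedes all of $J_b$ in $<_r$. Each $\sigma^p$ has two entries of each sign, so in both $J$ and $A$,
\begin{equation}\label{eq:balanced}
\text{if }i\ne j,\text{ then }i<_rj\text{ for exactly two directions }r.
\end{equation}

\begin{definition}
Let $r\ne s$. Three blocks form an \textit{$(r,s)$-triple} $(a,b,c)$ if
\[
c<_rb<_ra\qquad\text{and}\qquad c<_sa<_sb .
\]
By \eqref{eq:balanced} we then have $a<_tc$ and $b<_tc$ in the two remaining directions $t$.
\end{definition}

\begin{lemma}\label{lem:triples}
Let $r\ne s$. Every set $B\subset A$ with $|B|>2L^3$ contains an $(r,s)$-triple.
\end{lemma}

\begin{proof}
There is exactly one $p\in\{1,2,3\}$ with $\sigma^p_r=\sigma^p_s$, and then $\sigma^{p+1}_r\ne\sigma^{p+1}_s$. Group the elements of $B$ by their first $p-1$ entries. From each group remove the elements $c$ for which $\sigma^p_rc_p$ is smallest. This removes at most $L^3$ elements, so more than $L^3$ remain. Hence two of the remaining elements, $a$ and $b$, differ only in entry $p+1$. They are ordered oppositely by $<_r$ and $<_s$, and we label them so that $b<_ra$. Any element $c$ removed from their group precedes both of them in $<_r$ and in $<_s$.
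\end{proof}

\subsection{The sets}
Let $N$ be a large multiple of $P$. It is chosen last, and $o(1)$ always refers to $N\to\infty$ with $K$ and $m$ fixed. Let $\pi_r(j)\in\{1,\dots,|J|\}$ be the position of $j$ in the order $<_r$, and put
\[
n_{j,r}=N^{\pi_r(j)},\qquad D_{j,r}=Pn_{j,r}.
\]
Let $\Lambda_j$ be the set of all $\lambda\in\D^4$ for which there are integers $\nu_1,\dots,\nu_4\in(-Q/2,Q/2]$ with
\begin{equation}\label{eq:points}
\lambda_r^{n_{j,r}}=\exp\Big(\frac{-1+2\pi \mathrm{i}\,\nu_r}{P}\Big)\quad(1\le r\le4),\qquad \nu_1+\dots+\nu_4\equiv0\pmod Q .
\end{equation}
For $\lambda\in\Lambda_j$ we have
\begin{equation}\label{eq:basic}
\lambda_r^{D_{j,r}}=e^{-1},\qquad|\lambda_r|=e^{-1/D_{j,r}},\qquad\text{and}\qquad|\Lambda_j|=Q^3\prod_{r=1}^4n_{j,r}.
\end{equation}
In particular the sets $\Lambda_j$ are pairwise disjoint. Until the end of \S\ref{sec:difficult} we write
\[
\Lambda=\bigcup_{j\in J}\Lambda_j .
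\]

\section{The simpler estimate: a large Gram matrix}\label{sec:simple}

For a set $R$ of directions let
\[
S_R(z,\mu)=\prod_{r\in R}\frac1{1-z_r\overline{\mu_r}}
\]
be the Szeg\H{o} kernel of the Hardy space $H^2(\D^R)$. We write $S$ when $R$ contains all four directions. In this section all norms of functions are Hardy space norms. We shall see that the kernels belonging to different sets $\Lambda_j$ can hardly cancel each other, even after one coordinate is forgotten.

\begin{lemma}\label{lem:onevariable}
Fix $j$ and $r$, and write $n=n_{j,r}$. If $f\in H^2(\D)$ lies in the span of the Szeg\H{o} kernels at the points $\lambda_r$, $\lambda\in\Lambda_j$, then
\[
\sum_{l<n}|\hat f(l)|^2\le\frac{e^2}K\norm f^2,\qquad\sum_{l\ge Nn}|\hat f(l)|^2=e^{-2N/P}\norm f^2 .
\]
\end{lemma}

\begin{proof}
Let $Y$ be the set of these points and let $D=Pn$. Then $\hat f(l)=\sum_{y\in Y}x_y\bar y^{\,l}$ for some coefficients $x_y$. By \eqref{eq:basic}, $\hat f(l+D)=e^{-1}\hat f(l)$. This gives the second formula, because $Nn=(N/P)D$.

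The points of $Y$ are distinct $D$-th roots of unity multiplied by $e^{-1/D}$. By orthogonality of characters,
\[
\norm f^2\ge\sum_{l<D}|\hat f(l)|^2\ge e^{-2}D\sum_y|x_y|^2 .
\]
By \eqref{eq:points}, these roots of unity fall into at most $Q$ cosets of the group of $n$-th roots of unity. The Cauchy--Schwarz inequality over the cosets, followed by orthogonality within each coset, gives
\[
\sum_{l<n}|\hat f(l)|^2\le Qn\sum_y|x_y|^2=\frac DK\sum_y|x_y|^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:nocancel}
The following holds for all sufficiently large $N$. If $|R|\ge3$ and $f_j\in\operatorname{span}\{S_R(\cdot,\mu):\mu\in\Lambda_j\}$ for $j\in J$, then
\[
\Big\|\sum_jf_j\Big\|^2\ge\Big|\sum_jf_j(0)\Big|^2+\Big(1-\frac{30}K\Big)\sum_j\norm{f_j}^2 .
\]
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the orthogonal projection onto the span of the monomials with exponents in $\prod_{r\in R}[n_{j,r},Nn_{j,r})$. These boxes are pairwise disjoint and do not contain $0$. Put $\eta=e^{-N/P}$.

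The function $f_j$ lies in the tensor product of the spaces considered in Lemma \ref{lem:onevariable}. That lemma bounds the norms of two operators on such a space, and the bounds persist after tensoring with an identity. Therefore
\[
\norm{\Pi_jf_j}^2\ge\big(1-4e^2/K-4\eta^2\big)\norm{f_j}^2 .
\]
Let $i\ne j$. Since $R$ omits at most one direction, \eqref{eq:balanced} provides $r\in R$ with $i<_rj$, that is, with $n_{j,r}\ge Nn_{i,r}$. Hence $\norm{\Pi_jf_i}\le\eta\norm{f_i}$. For $f=\sum_jf_j$ it follows that
\[
\Big(\sum_j\norm{\Pi_jf}^2\Big)^{1/2}\ge\Big(\sqrt{1-4e^2/K-4\eta^2}-\eta|J|\Big)\Big(\sum_j\norm{f_j}^2\Big)^{1/2}.
\]
To finish, note that $\norm f^2\ge|f(0)|^2+\sum_j\norm{\Pi_jf}^2$, that $4e^2<30$, and that $\eta=o(1)$.
\end{proof}

\begin{prop}\label{prop:kernel}
Let $\kappa=K/60$, and for $\lambda,\mu\in\Lambda$ define
\[
k(\lambda,\mu)=\begin{cases}S(\lambda,\mu)&\text{if $\lambda$ and $\mu$ lie in the same }\Lambda_j,\\ \kappa\,S(\lambda,\mu)&\text{otherwise.}\end{cases}
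\]
For all sufficiently large $N$, $k$ is an admissible kernel on $\Lambda$ and $\norm{G^k_\Lambda}\ge\kappa$.
\end{prop}

\begin{proof}
Define $k_R$ in the same way, with $S_R$ in place of $S$. Given a vector $x$, put $f_j=\sum_{\mu\in\Lambda_j}x_\mu S_R(\cdot,\mu)$. If $|R|\ge3$, Lemma \ref{lem:nocancel} gives
\begin{equation}\label{eq:form}
\begin{split}
\sum_{\lambda,\mu}k_R(\lambda,\mu)\overline{x_\lambda}x_\mu&=\kappa\Big\|\sum_jf_j\Big\|^2-(\kappa-1)\sum_j\norm{f_j}^2\\
&\ge\kappa\Big|\sum_\mu x_\mu\Big|^2+\frac12\sum_j\norm{f_j}^2 .
\end{split}
\end{equation}
For $|R|=4$ this shows that $k$ is positive definite. If $R$ is the complement of $\{r\}$, then $k_R=(1-\lambda_r\overline{\mu_r})k$. So $k$ is admissible.

Now take $x_\lambda=1/k(\lambda,\lambda)=\prod_r(1-|\lambda_r|^2)$. By \eqref{eq:gramnorm} and \eqref{eq:form}, $\norm{G^k_\Lambda}\ge\kappa\sum_\lambda x_\lambda$. On $\Lambda_j$ we have $1-|\lambda_r|^2\ge1/D_{j,r}$. Using \eqref{eq:basic} and \eqref{eq:QP}, we conclude that
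\[
\sum_{\lambda\in\Lambda} x_\lambda\ge\frac{|J|Q^3}{P^4}=\frac{\theta|J|}{Q}=1 .\qedhere
\]
\end{proof}

\section{Towards the difficult estimate: cut-off functions}\label{sec:cutoff}

The number $N$ plays no role in this section. We treat the powers $z_r^{n_{j,r}}$ as independent variables $w_{j,r}$. Thus we work on the torus $\Omega=(\T^4)^J$, with points $w=(w_j)_{j\in J}$ and $w_j=(w_{j,1},\dots,w_{j,4})$. Put
\[
\beta(\xi)=\frac1K\sum_{l=0}^{K-1}\xi^l,\qquad\chi(w_j)=\prod_{r=1}^4|\beta(w_{j,r})|^2 .
\]
Then $0\le\chi\le1$. Since $K|\beta|^2$ is a Fej\'er kernel,
\begin{equation}\label{eq:chi}
\chi(w_j)=\theta+\sum_{\alpha\in E}q_\alpha\re w_j^\alpha,\qquad q_\alpha>0,\qquad\sum_{\alpha\in E}q_\alpha\le1,
\end{equation}
where $E=\{\alpha\in\Z^4\setminus\{0\}:\max_r|\alpha_r|<K\}$. Note that $|E|\le16K^4$.

The function $\sum_j\chi(w_j)$ has mean $Q$ and maximum $K^4Q$. We want to bring its maximum down to the size of its mean. The multipliers that we use for this must be almost positive, and their spectra must lie in the following sets.

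\begin{definition}
Let $\gamma=(\gamma_{j,t})\in(\Z^4)^J$ be the exponent of a character of $\Omega$, and let $t$ be a direction. If the $\gamma_{j,t}$, $j\in J$, are not all zero, the \textit{$t$-leading index} of $\gamma$ is the $<_t$-greatest $j$ with $\gamma_{j,t}\ne0$. We call $\gamma$ \textit{$t$-positive} if this index $j$ exists and $\gamma_{j,t}>0$.

Given a block $c$, we call the direction $t$
\begin{itemize}
\item \textit{low} for $\gamma$ if every $j$ with $\gamma_{j,t}\ne0$ precedes $J_c$ in $<_t$;
\item \textit{high} for $\gamma$ if $\gamma$ is $t$-positive and its $t$-leading index follows $J_c$ in $<_t$.
\end{itemize}
Let $\Gamma_c$ be the set of $\gamma$ for which every direction is low or high, and at least one is high.
\end{definition}

The set $\Gamma_c$ is closed under addition and does not contain $0$. The same is true of the set of $t$-positive exponents. From now on let
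\[
\epsilon=1/\log Q\in(0,1/2).
\]

\begin{prop}\label{prop:cutoff}
If $m$ is large enough in terms of $K$, there are trigonometric polynomials $\Phi_c$, $c\in A$, on $\Omega$ such that:
\begin{enumerate}[(i)]
\item $|\Phi_c|\le1$ and $|\arg\Phi_c|\le\epsilon\pi/2$;
\item the mean $\phi_c$ of $\Phi_c$ is at least $1/3$, and $\Phi_c-\phi_c$ has spectrum in $\Gamma_c$;
\item $\displaystyle\sum_{c\in A}\sum_{j\in J_c}\chi(w_j)\,|\Phi_c(w)|\le4Q$ for every $w\in\Omega$.
\end{enumerate}
\end{prop}

\begin{remark}\label{rem:calculus}
We shall use the following fact twice. Let $\Gamma$ be a set of exponents which is closed under addition, and let $f\in C(\Omega)$ have spectrum in $\Gamma$. Suppose that $x>0$, that $\re(x+f)>0$, and that $h$ is holomorphic in the right half-plane. Then $h(x+f)-h(x)$ has spectrum in $\Gamma$. This is clear when $h$ is a polynomial, and the general case follows by uniform approximation.
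\end{remark}

For $\alpha\in E$, say that a block $a$ is \textit{$\alpha$-biased} at $w$ if
\[
\sum_{j\in J_a}\re w_j^\alpha\ge\theta m .
\]
The next lemma detects this event by a function which is analytic in one direction. Put
\[
\delta=e^{-m\theta^2/4},\qquad v_0=\Big(\frac{\delta}{1+\delta}\Big)^{1/3}.
\]

\begin{lemma}\label{lem:signal}
Let $a\in A$ and $\alpha\in E$, and let $r$ be a direction with $\alpha_r\ne0$. There is a continuous function $v=v_{a,\alpha,r}$ on $\Omega$, depending only on the variables $w_{j,t}$ with $j\in J_a$ and $\alpha_t\ne0$, such that:
\begin{enumerate}[(i)]
\item $|v|\le1$ and $|\arg v|\le\pi/6$;
\item $|v|\ge2^{-1/3}$ wherever $a$ is $\alpha$-biased;
\item every exponent in the spectrum of $v-v_0$ is $r$-positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_j=w_j^\alpha$ if $\alpha_r>0$, and $y_j=w_j^{-\alpha}$ if $\alpha_r<0$. With $\tau=\theta/2$, set
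\[
U=1+\tau\sum_{j\in J_a}y_j\prod_{i\in J_a,\ i<_rj}(1+\tau\re y_i).
\]
All exponents occurring in $U-1$ are $r$-positive. By telescoping,
\[
\re U=\prod_{j\in J_a}(1+\tau\re y_j)>0 .
\]
Recall that $\log(1+x)\ge x-x^2$ for $|x|\le1/2$. So, wherever $a$ is $\alpha$-biased, $\log\re U\ge m(\tau\theta-\tau^2)=m\theta^2/4$, which means that $\re(\delta U)\ge1$. Define
\[
v=\Big(\frac{\delta U}{1+\delta U}\Big)^{1/3}.
\]
The fraction takes its values in the disc $|\xi-1/2|<1/2$, which gives (i). Its modulus is at least $1/2$ when $\re(\delta U)\ge1$, which gives (ii). Remark \ref{rem:calculus} gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cutoff}]
For each $\alpha\in E$ fix a direction $r(\alpha)$ with $\alpha_{r(\alpha)}\ne0$, and any other direction $s(\alpha)$. Given a block $c$, let $\mathcal T_c$ be the set of all $(\alpha,a,b)$ such that $(a,b,c)$ is an $(r(\alpha),s(\alpha))$-triple. It has at most $n_0=|E|L^8$ elements. We say that $c$ is \textit{covered} at $w$ if, for some $(\alpha,a,b)\in\mathcal T_c$, both $a$ and $b$ are $\alpha$-biased at $w$.

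Let $(\alpha,a,b)\in\mathcal T_c$, and write $r=r(\alpha)$ and $s=s(\alpha)$. Put
\[
X_{\alpha,a,b}=(v-v_0)(v'-v_0),\qquad v=v_{a,\alpha,r},\qquad v'=\begin{cases}v_{b,\alpha,s}&\text{if }\alpha_s\ne0,\\ v_{b,\alpha,r}&\text{if }\alpha_s=0.\end{cases}
\]
We claim that every exponent in the spectrum of $X_{\alpha,a,b}$ belongs to $\Gamma_c$. We check the directions in turn.
\begin{itemize}
\item Since $c<_rb<_ra$, the $r$-leading index comes from the factor $v-v_0$, and $r$ is high.
\item If $\alpha_s\ne0$, then $s$ is high in the same way, because $c<_sa<_sb$. If $\alpha_s=0$, no variable $w_{j,s}$ occurs, and $s$ is low.
\item In the other two directions $a$ and $b$ precede $c$, so these directions are low.
\end{itemize}

By Lemma \ref{lem:signal}(i), $\re X_{\alpha,a,b}\ge\frac12|v||v'|-2v_0$. Hence each term of the sum
\[
W_c=\frac1{n_0}\sum_{(\alpha,a,b)\in\mathcal T_c}\Big(2+\frac{X_{\alpha,a,b}}{v_0}\Big)
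\]
has nonnegative real part. By Lemma \ref{lem:signal}(ii), $\re W_c\ge1/(4n_0v_0)$ wherever $c$ is covered. Moreover, $W_c$ is the sum of a constant in $[0,2]$ and a function with spectrum in $\Gamma_c$.

By Remark \ref{rem:calculus}, the continuous function $(1+W_c)^{-\epsilon}$ therefore has properties (i) and (ii). Wherever $c$ is covered, its modulus is at most
\[
(4n_0v_0)^\epsilon\le\exp\Big(\frac{\log(4n_0)-m\theta^2/12}{\log(\theta L^4m)}\Big).
\]
Here $n_0$, $\theta$ and $L$ depend only on $K$. We now fix $m$ so large that the right side is at most $\theta/2$. Let $\Phi_c$ be a Fej\'er mean of $(1+W_c)^{-\epsilon}$ which approximates it uniformly to within $\theta/2$. Taking Fej\'er means preserves (ii), and it preserves (i) by convexity. In addition, $|\Phi_c|\le\theta$ wherever $c$ is covered.

To prove (iii), fix $w$ and divide the blocks into three classes.
\begin{itemize}
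\item The covered blocks contribute at most $\theta|J|=Q$ to the sum.
\item Consider the uncovered blocks which are not $\alpha$-biased for any $\alpha$. By \eqref{eq:chi}, each of them satisfies $\sum_{j\in J_c}\chi(w_j)\le2\theta m$. Together they contribute at most $2Q$.
\item For each $\alpha$, the set of uncovered $\alpha$-biased blocks contains no $(r(\alpha),s(\alpha))$-triple, since the last block of such a triple would be covered. By Lemma \ref{lem:triples}, this set has at most $2L^3$ elements. So the remaining blocks contribute at most $2L^3|E|m\le32K^4L^3m=Q$.
\end{itemize}
Adding the three bounds gives (iii).
\end{proof}

\section{The difficult estimate: a bounded interpolation constant}\label{sec:difficult}

The integer $m$ and the polynomials $\Phi_c$ are now fixed. We first treat a single piece of $\Lambda$.

\begin{lemma}\label{lem:piece}
For every $j\in J$ we have $M(\Lambda_j)\le e^8$.
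\end{lemma}

\begin{proof}
For a root $y$ of the equation $y^D=e^{-1}$, put $\ell_y(\xi)=\frac1D\sum_{l=0}^{D-1}(\xi/y)^l$. This polynomial equals $1$ at $y$ and vanishes at the other roots. By orthogonality of characters, for $|\xi|\le1$,
\[
\sum_y|\ell_y(\xi)|^2=\frac1D\sum_{l=0}^{D-1}|\xi|^{2l}e^{2l/D}\le e^2 .
\]
Use this with $D=D_{j,r}$ in the $r$-th variable. By \eqref{eq:basic}, data $x_\lambda$ bounded by $1$ are interpolated by $\sum_{\lambda\in\Lambda_j}x_\lambda\prod_r\ell_{\lambda_r}(z_r)^2$, and this function is bounded by $e^8$.
\end{proof}

\begin{prop}\label{prop:interp}
There is an absolute constant $M_0$ such that $M(\Lambda)\le M_0$ for all sufficiently large $N$.
\end{prop}

\begin{proof}
We shall construct functions $h_j$ to which Lemma \ref{lem:glue} applies. Throughout the proof we substitute
\[
w_{j,r}=z_r^{n_{j,r}},\qquad\text{and put}\qquad\zeta_j=(w_{j,1}w_{j,2}w_{j,3}w_{j,4})^K .
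\]

\textit{Step 1: polynomials which separate the pieces.} For $j\in J_c$ and $z\in\T^4$ define
\[
F_j(z)=\zeta_j\,\chi(w_j)\,\Phi_c(w)=\Phi_c(w)\prod_{r=1}^4w_{j,r}\,\beta(w_{j,r})^2 .
\]
The two expressions agree because $\xi^K|\beta(\xi)|^2=\xi\beta(\xi)^2$ on $\T$.

Expand the right side in characters of $\Omega$. There are finitely many terms, and neither their coefficients nor their exponents depend on $N$. Each exponent has the form $\gamma+\gamma'$, where $\gamma\in\Gamma_c\cup\{0\}$, and $\gamma'$ involves only $w_j$ and has four positive entries. After the substitution, the exponent of $z_t$ is
\[
\sum_{i\in J}(\gamma+\gamma')_{i,t}\,N^{\pi_t(i)} .
\]
This is a polynomial in $N$ with positive leading coefficient. Its degree is $\pi_t(j)$ if $t$ is low for $\gamma$, and is greater than $\pi_t(j)$ if $t$ is high. So for large $N$ the function $F_j$ is an analytic polynomial in $z$, and $|F_j|\le1$ on $\D^4$.

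On $\Lambda_i$ we have $|\lambda_t|=\exp(-P^{-1}N^{-\pi_t(i)})$. Hence one of our monomials is $o(1)$, uniformly on $\Lambda_i$, as soon as the above degree exceeds $\pi_t(i)$ for some $t$. If $i\ne j$, this applies to all the monomials, because $i<_tj$ for some $t$. If $i=j$, it applies to all those with $\gamma\ne0$. Consequently
\begin{equation}\label{eq:off}
F_j=o(1)\quad\text{on }\Lambda_i\quad(i\ne j),
\end{equation}
and $F_j=\phi_c\prod_rw_{j,r}\beta(w_{j,r})^2+o(1)$ on $\Lambda_j$.

By \eqref{eq:points}, on $\Lambda_j$ we have $w_{j,r}=e^{-1/P}e^{\mathrm{i}\vartheta}$ with $|\vartheta|\le\pi/K$. Then $|\beta(e^{\mathrm{i}\vartheta})|\ge2/\pi$ and $|\beta(w_{j,r})-\beta(e^{\mathrm{i}\vartheta})|\le K/P\le1/8$, so that $|\beta(w_{j,r})|\ge1/2$. Also $\prod_r|w_{j,r}|\ge1/2$ and $\phi_c\geq1/3$. Thus, for large $N$,
\begin{equation}\label{eq:on}
|F_j|\ge2^{-11}\quad\text{on }\Lambda_j .
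\end{equation}

\textit{Step 2: an analytic majorant.} For $|\xi|\le1$ put
\[
u(\xi)=1+Q(1-\xi),\qquad\psi(\xi)=\frac{u(\xi)^{\epsilon-1}-u(0)^{\epsilon-1}}{\xi}.
\]
Since $\re u\ge1$, the function $\psi$ is holomorphic near the closed disc and $|\psi|\le2$. Write $u_j=u(\zeta_j)$ and define
\[
g_j=\frac{F_j}{u_j^2},\qquad V=\sum_{j\in J}F_j\,\psi(\zeta_j).
\]
These functions are holomorphic near the closed polydisc. We claim that
\begin{equation}\label{eq:majorant}
\re V\ge\frac12\sum_{j\in J}|g_j|-4e\qquad\text{on }\T^4 .
\end{equation}

On $\T^4$, for $j\in J_c$, we have
\[
F_j\psi(\zeta_j)=\chi(w_j)\,\Phi_c\,u_j^{\epsilon-1}-(1+Q)^{\epsilon-1}\chi(w_j)\,\Phi_c .
\]
By Proposition \ref{prop:cutoff}(i), the argument of $\Phi_cu_j^{\epsilon-1}$ has modulus at most $(1-\epsilon)|\arg u_j|+\epsilon\pi/2$. The cosine is concave on $[0,\pi/2]$ and vanishes at $\pi/2$. So the cosine of this argument is at least
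\[
(1-\epsilon)\cos(\arg u_j)\ge\frac1{2|u_j|}.
\]
Since $|u_j|\geq1$, we get $\re(\Phi_cu_j^{\epsilon-1})\ge\frac12|\Phi_c||u_j|^{-2}$. The choice of $\epsilon$ gives $(1+Q)^{\epsilon-1}\le Q^{\epsilon-1}=e/Q$. Therefore
\[
\re\big(F_j\psi(\zeta_j)\big)\ge\frac12|g_j|-\frac eQ\,\chi(w_j)|\Phi_c| .
\]
Summing over $j$ and applying Proposition \ref{prop:cutoff}(iii), we obtain \eqref{eq:majorant}.

\textit{Step 3: conclusion.} Let $h_j=e^{-V}g_j$. Since $xe^{-x/2}\le1$ for $x\ge0$, inequality \eqref{eq:majorant} gives $\sum_j|h_j|\le e^{4e}$ on $\T^4$. The same bound holds on $\D^4$, by the maximum principle for the sums $\sum_j\omega_jh_j$ with $|\omega_j|=1$.

On $\Lambda_j$ the congruence in \eqref{eq:points} gives $\zeta_j=e^{-4/Q}$, and so $1\le u_j\le5$. By \eqref{eq:off}, $|V|\le2+o(1)$ there. Together with \eqref{eq:on} and \eqref{eq:off}, this shows that for large $N$,
\[
|h_j|\ge c_0:=\frac{2^{-11}}{25e^3}\qquad\text{and}\qquad\sum_{i\ne j}|h_i|=o(1)\qquad\text{on }\Lambda_j .
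\]
Lemmas \ref{lem:glue} and \ref{lem:piece} now yield the proposition with $M_0=2e^{4e+8}/c_0$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Given $K$, choose $m$ as in Proposition \ref{prop:cutoff}. Then choose $N$ so large that Propositions \ref{prop:kernel} and \ref{prop:interp} both apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:finite} with $K=60n$, and append $d-4$ zero coordinates to each point. For every $n\geq1$ we obtain a finite set $\Lambda^{(n)}\subset\D^d$ with $M(\Lambda^{(n)})\le M_0$, and an admissible kernel $k_n$ on it whose normalized Gram matrix has norm at least $n$.

\textit{The sequence.} The properties just listed are preserved when an automorphism $\varphi$ of $\D$ is applied to the first coordinate. Indeed, $1-\varphi(\xi)\overline{\varphi(\xi')}$ equals $1-\xi\overline{\xi'}$ multiplied by a positive semidefinite function of rank one.

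Let $\rho(z)=(1+z_1)/(1-z_1)$ and let $b\ge3$. Using dilations and vertical translations of the right half-plane, we may assume that $|\rho-\mathrm{i}nb|\le1$ on $\Lambda^{(n)}$. The functions $h_n=(1+\rho-\mathrm{i}nb)^{-2}$ satisfy $\sum_n|h_n|\le5$ on $\D^d$. On $\Lambda^{(n)}$ we have
\[
|h_n|\ge\frac14,\qquad\sum_{l\ne n}|h_l|\le2\sum_{l\ge1}\frac1{(lb-1)^2}.
\]
If $b$ is large, Lemma \ref{lem:glue} shows that $\Lambda=\bigcup_n\Lambda^{(n)}$ is interpolating for $H^\infty(\D^d)$. Write $M=M(\Lambda)$.

\textit{The kernel.} Let $\norm{\cdot}_n$ be the norm, on the functions on $\Lambda^{(n)}$, for which $k_n$ is the reproducing kernel. After multiplying $k_n$ by a small positive constant, we may assume that $\norm x_n\ge M\max|x|$ for all $x$. Let $\mathcal H$ be the Hilbert space of all $f\in H^2(\D^d)$ with
\[
\norm f_{\mathcal H}^2=\norm f_{H^2}^2+\sum_n\norm{f|_{\Lambda^{(n)}}}_n^2<\infty,
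\]
and let $k$ be its reproducing kernel. It is holomorphic in the first variable. Multiplication by a coordinate does not increase any term of this norm, so $(1-\lambda_r\overline{\mu_r})k$ is positive semidefinite for each $r$.

To see that $k$ is positive definite, note that for each $p\in\D^d$ there is a bounded holomorphic function which equals $1$ at $p$ and vanishes on $\Lambda\setminus\{p\}$. For $p\in\Lambda$ this is clear. For $p\notin\Lambda$, take $1-\sum_r(z_r-p_r)f_r$, where $f_r$ interpolates the bounded data $\overline{(\lambda_r-p_r)}/|\lambda-p|^2$. These functions and their products with polynomials belong to $\mathcal H$. Hence the point evaluations on $\mathcal H$ are linearly independent, and $k$ is an admissible kernel.

The restriction of $k$ to $\Lambda^{(n)}$ is the reproducing kernel for the norm
\[
x\mapsto\inf\{\norm f_{\mathcal H}:f=x\text{ on }\Lambda^{(n)}\}.
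\]
This norm is at least $\norm x_n$. It is at most $\sqrt2\norm x_n$, as we see by interpolating $x$ on $\Lambda^{(n)}$ and zero on the rest of $\Lambda$. So $\frac12k_n\le k\le k_n$ on $\Lambda^{(n)}$ in the sense of quadratic forms. By \eqref{eq:gramnorm}, $\norm{G^k_\Lambda}\ge n/2$ for every $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:union}]
Take $\Lambda$ and $k$ from Theorem \ref{thm:main}. The number $\norm{G^k_\Lambda}$ is the best Bessel bound of the normalized kernel functions, so it is subadditive in $\Lambda$. If $\Lambda$ were a finite union of interpolating sequences for the Schur--Agler algebra, each of them would have finite $M_{\SA}$ by the open mapping theorem. Lemma \ref{lem:gram} would then make $G^k_\Lambda$ bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vN}]
Suppose that such a constant $C$ exists. Approximating by Fej\'er means, we get $\norm f_{\SA}\le C\norm f_\infty$ for every $f\in H^\infty(\D^d)$. The two algebras then have the same interpolating sequences, which contradicts Corollary \ref{cor:union}.
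\end{proof}

\section{Final remarks}\label{sec:final}

\subsection{Where four variables are needed}
Lemma \ref{lem:nocancel} uses the fact that, for any two indices and any three directions, each index exceeds the other in one of those directions. So each index must exceed the other in at least two directions. With only three linear orders this is impossible. Our proof therefore gives no information about the tridisc.

\subsection{An open problem}
In view of \cite{AM} and Theorem \ref{thm:main}, one case of Question \ref{q:AM} remains.

\begin{ques}
Is every interpolating sequence for $H^\infty(\D^3)$ interpolating for the Schur--Agler algebra of $\D^3$?
\end{ques}

\appendix
\section{Proofs of the standard lemmas}

\begin{proof}[Proof of Lemma \ref{lem:glue}]
Let $x$ be a function on $\Lambda$ with $|x|\le1$. Choose $f_j$ with $f_j=x/h_j$ on $\Lambda_j$ and $\norm{f_j}_\infty\le M/c$. The series $f=\sum_jf_jh_j$ converges pointwise, with partial sums bounded by $CM/c$. So $f$ is holomorphic and $\norm f_\infty\le CM/c$. On $\Lambda_j$ we have
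\[
|f-x|\le\frac Mc\sum_{i\ne j}|h_i|\le\frac12 .
\]
Repeating the argument with the error and summing the resulting geometric series, we obtain an exact extension of norm at most $2CM/c$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gram}]
We may assume that $\Lambda$ is finite. In the Hilbert space with kernel $k$, let $e_\lambda$ be the normalized kernel functions and let $Z=(Z_1,\dots,Z_d)$ be the coordinate multiplications. These are commuting contractions. Letting $\varrho\uparrow1$ in the inequality $\norm{f(\varrho Z)}\le\norm f_{\SA}$, we see that multiplication by $f$ has norm at most $\norm f_{\SA}$. Its adjoint maps $e_\lambda$ to $\overline{f(\lambda)}e_\lambda$. Interpolating signs $\varepsilon_\lambda=\pm1$ therefore gives
\[
\Big\|\sum_\lambda x_\lambda e_\lambda\Big\|^2\le M_{\SA}(\Lambda)^2\,\Big\|\sum_\lambda\varepsilon_\lambda x_\lambda e_\lambda\Big\|^2 .
\]
The average of the last squared norm over all signs is $\sum_\lambda|x_\lambda|^2$.
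\end{proof}

\end{document}
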